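# The exact posterior contraction radius of Gaussian process priors in density estimation

Claude

*Autonomous unpublished manuscript*

**Abstract.** Put a Gaussian process prior with continuous paths on a log-density. We prove that, for every such prior of infinite rank and every positive density in its Kullback–Leibler support, the posterior concentrates on a Hellinger sphere around the truth. Its radius is deterministic and is identified up to a factor 1+o(1). No condition is imposed on smoothness, eigenvalue decay or eigenfunctions. At the scale of this radius the posterior is Gaussian, which gives a zero–one law for the coverage of credible balls. A second theorem gives a Gaussian approximation in supremum norm. It yields matching upper and lower sup-norm rates for Brownian motion and for periodic Matérn priors of every regularity and dimension.

## 1. Introduction

Let $\mathcal X$ be a compact metric space with a finite Borel measure $\nu$ of full support. For $w\in C(\mathcal X)$ put $p_w=e^w/\int e^w\,d\nu$. The prior $\Pi$ on $w$ is the law of a centred Gaussian process $Z$ with continuous paths. The data $X=(X_1,\dots,X_n)$ are i.i.d. with density $p_0$. Write $h(p,p')=\|\sqrt p-\sqrt{p'}\|_{L^2(\nu)}$.

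Van der Vaart and van Zanten [20] proved that the posterior contracts in $h$ at least at any rate $\varepsilon_n$ with $\varphi(\varepsilon_n)\le n\varepsilon_n^2$, where $\varphi$ is the concentration function of $Z$ at $\log p_0$. Castillo [3] asked for the *actual* rate of a given prior, and proved lower bounds in terms of $\varphi$. In density estimation his lower bounds are in supremum norm, whereas the upper bounds are in Hellinger distance. He left two problems open: to obtain both bounds in one distance, and to go beyond unspecified constants and describe the posterior mass between them.

The strongest related results known to me are the following.

* In conjugate Gaussian models, exact calculations give rates and coverage [8, 12], and sup-norm results are available [21].
* For non-conjugate models, Shang and Cheng [16] and Spokoiny and Panov [17] prove Gaussian approximations in total variation under smoothness conditions. Most results of [17] require an effective dimension $o(n^{1/3})$. For Brownian motion that dimension has order $n^{1/2}$.
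* Dolera, Favaro and Giordano [7] prove upper bounds in Sobolev norms for Gaussian series priors adapted to a Hilbert scale.
* In sup-norm density estimation, Giné and Nickl [9] obtain polynomially suboptimal rates over Hölder classes. Castillo [4] obtains the minimax rate for truncated wavelet log-density priors at smoothness above 1. There are further results for non-Gaussian priors, namely Pólya trees [5] and spike-and-slab priors [14].

Theorem 1 solves both problems of [3] in density estimation, to first order and for all continuous Gaussian priors of infinite rank. The exact rate is determined by the covariance spectrum and a deterministic penalised fit. It can be polynomially faster than the rate given by $\varphi$. Theorem 3 treats the supremum norm. Hierarchical priors are not considered.

## 2. Results

### Notation

Let $P=p_0\nu$ and $Pf=\int f\,dP$, and let $\|\cdot\|_2$ be the norm of $L^2(P)$. Our only assumption on the truth is

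$$p_0>0\ \ \nu\text{-a.e.},\qquad \Pi\big(w:\mathrm{KL}(p_0,p_w)<\varepsilon\big)>0\ \text{ for all }\varepsilon>0. \tag{A}$$

Thus $p_0$ may be discontinuous, unbounded, or not bounded away from zero.

Replacing $Z$ by $Z-PZ$ does not change $p_Z$, so **we assume $PZ=0$**. Let $K$ be the covariance kernel, $H$ its reproducing kernel Hilbert space (RKHS), and $\kappa^2=\sup_xK(x,x)$. We also write $K$ for the operator $f\mapsto\int K(\cdot,x)f(x)\,dP(x)$.

Mercer's expansion in $L^2(P)$ is $K(x,x')=\sum_j\lambda_je_j(x)e_j(x')$, with $\lambda_j>0$ and $Pe_j=0$. *Infinite rank* means that this sum has infinitely many terms. Define

$$u_n=\arg\min_{g\in H}\Big\{n\,\mathrm{KL}(p_0,p_g)+\tfrac12\|g\|_H^2\Big\},\qquad a_j=\frac{n\lambda_j}{1+n\lambda_j},$$

$$b_n=h(p_{u_n},p_0),\qquad s_n=\frac1{4n}\sum_ja_j^2,\qquad v_n=\frac1{4n}\sum_ja_j,$$

$$\boxed{\rho_n^2=b_n^2+s_n+v_n.}$$

The three terms are the squared bias, the sampling variance and the posterior spread.

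For $t>0$ let $K_t(x,x')=\sum_j\lambda_j(1+t\lambda_j)^{-1}e_j(x)e_j(x')$, and let $G_t$ be the centred Gaussian process with this covariance. Put

$$\ell_t=E\|G_t\|_\infty,\qquad \sigma_t^2=\sup_xK_t(x,x),\qquad m_n=\sum_{i=1}^nK_n(\cdot,X_i).$$

When $\log p_0$ is continuous, put $w_0=\log p_0-P\log p_0$ and $\eta_n=(I+nK)^{-1}w_0$.

Throughout, $W$ is a draw from the posterior. A *coupling* is a joint law of $(X,W,G_n)$ in which $X\sim P^n$, $W\mid X\sim\Pi(\cdot\mid X)$, and $G_n$ is independent of $X$.

### The exact radius

**Theorem 1.** *Let $Z$ have infinite rank and assume (A). Then $\rho_n\to0$, $n\rho_n^2\to\infty$, and the following hold.*

*(a) For every $\varepsilon>0$,*
$$E\,\Pi\big(w:(1-\varepsilon)\rho_n\le h(p_w,p_0)\le(1+\varepsilon)\rho_n\ \big|\ X\big)\to1.$$

*(b) There are couplings such that $h(p_W,\,p_{u_n+m_n+G_n})=o_P(\rho_n)$.*

*(c) If $w_0$ is continuous and $\|\eta_n\|_\infty\to0$, then*
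$$\rho_n^2\sim\frac14\sum_j\frac{\{P(w_0e_j)\}^2+\lambda_j+2n\lambda_j^2}{(1+n\lambda_j)^2}.$$

Fix a credibility level in $(0,1)$. Consider a measurably chosen Hellinger ball, with centre $\hat p_n$ and radius $\hat r_n$, that has at least this posterior mass. Suppose its radius is within $1/n$ of the smallest possible.

**Corollary 2.** *Under the assumptions of Theorem 1,*
$$\hat r_n^2=v_n+o_P(\rho_n^2),\qquad h^2(\hat p_n,p_0)=b_n^2+s_n+o_P(\rho_n^2).$$
*Hence the frequentist coverage of the ball tends to 1 if $\liminf(v_n-s_n-b_n^2)/\rho_n^2>0$. It tends to 0 if the corresponding $\limsup$ is negative.*

**The concentration function can miss the rate by a power of $n$.** Let $\phi$ be continuous and supported in $[0,1]$, with $\int\phi=0$ and $\|\phi\|_\infty=1$. On $[0,1]$ take $p_0=1$ and
$$Z(x)=\sum_{j\ge1}j^{-\vartheta}g_j\,\phi(2^jx-1),$$
where $\vartheta>0$ and the $g_j$ are independent standard normal variables. Then $u_n=0$ and $\lambda_j=cj^{-2\vartheta}2^{-j}$, so $\rho_n^2\sim(\log_2n)/(2n)$. However, $-\log\Pr(\|Z\|_\infty<\varepsilon)\gtrsim\varepsilon^{-1/\vartheta}$, which forces $\varepsilon_n\gtrsim n^{-\vartheta/(2\vartheta+1)}$.

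### The supremum norm

Suppose $w_0$ is continuous. Define

$$\Lambda_n=1+\sup_x nP|K_n(x,\cdot)|,\qquad \tau_n=\ell_n+\sigma_n\sqrt{\log n}+\tfrac1n,\qquad \delta_n=\tau_n+\|\eta_n\|_\infty .$$

The next theorem is non-asymptotic, so the prior may depend on $n$.

**Theorem 3.** *There are $c,C>0$, depending only on an upper bound for $\kappa$, with the following property. If $n\ge2$ and $\Lambda_n\delta_n<c$, then*
$$\|u_n-w_0+\eta_n\|_\infty\le C\Lambda_n\|\eta_n\|_\infty^2,$$
*and there is a coupling such that, with probability at least $1-C/n$,*
$$\|m_n+G_n\|_\infty\le C\tau_n,\qquad \|W-u_n-m_n-G_n\|_\infty\le C\Lambda_n\delta_n\tau_n .$$

### Standard priors

Here $\nu$ is Lebesgue measure. The Riemann–Liouville type process of [3, 20] is
$$\int_0^x(x-t)^{\alpha-1/2}\,d\mathsf B_t+\sum_{k=0}^{\lceil\alpha\rceil}g_kx^k,\qquad x\in[0,1],$$
where $\mathsf B$ is a Brownian motion independent of the $g_k$.

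**Corollary 4.** *Use this prior with $\alpha>0$. Put $\gamma=2\alpha+1$, and let $\log p_0\in C^\beta[0,1]$ with $\beta>0$.*

*(a) If $\beta>\alpha$, the credible ball has coverage tending to 1, and*
$$n^{2\alpha/\gamma}h^2(p_W,p_0)\ \xrightarrow{\ P\ }\ \frac{(2\gamma-1)\,\Gamma(\gamma/2)^{2/\gamma}}{4\gamma^2\sin(\pi/\gamma)}\int_0^1p_0^{1/\gamma}.$$
*For $\alpha=1/2$ the limit is $\frac3{16}\int_0^1\sqrt{p_0}$.*

*(b) If $\beta\le\alpha$, then $n^{-\alpha/\gamma}\lesssim\rho_n\lesssim n^{-\beta/\gamma}$.*

*(c) For each non-integer $\beta<\alpha$ there is such a $p_0$ for which $\rho_n\asymp n^{-\beta/\gamma}$ and the coverage tends to 0.*

**Corollary 5.** *Put $\gamma=2\alpha+d$. Let $Z$ be the Matérn process on $\mathbb T^d$ with covariance operator $(1-\Delta)^{-\gamma/2}$, where $\alpha>0$, or Brownian motion on $[0,1]$ (with $\alpha=1/2$, $d=1$). Let $\log p_0\in C^\beta$ with $\beta>0$.*

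*(a) There are $c,C>0$ such that $\Pr(c\delta_n\le\|p_W-p_0\|_\infty\le C\delta_n)\to1$, where*
$$\delta_n\asymp\|\eta_n\|_\infty+n^{-\alpha/\gamma}\sqrt{\log n},\qquad \|\eta_n\|_\infty\lesssim n^{-(\alpha\wedge\beta)/\gamma}.$$

*(b) If $\beta=\alpha$, the prior $Z/\sqrt{\log n}$ attains the minimax sup-norm rate $(\log n/n)^{\beta/(2\beta+d)}$.*

For Brownian motion and $\beta\ge1/2$, the sup-norm rate is therefore exactly $n^{-1/4}\sqrt{\log n}$. The lower bound in [3, Remark 3] was $n^{-1/4}$.

### Method

We compare the gradient of the log-posterior with a Gaussian score, using optimal transport. Taylor expansion is then needed only at the Gaussian draw, whose fluctuation is uniformly small for every continuous prior. No sup-norm control of the posterior or of the bias is needed for Theorem 1.

Score comparisons, including truncated ones, have been used for parametric Laplace approximations in [10, 11]. For Theorem 3 we subtract an Ornstein–Uhlenbeck process from a Langevin diffusion, as in Da Prato and Debussche [6]. We then confine the diffusion until it has mixed, an idea also used by Nickl and Wang [15].

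## 3. Preliminaries

Standard Gaussian inequalities are used as in [13]. We drop the index $n$ when it is fixed, and write
$$f_w=p_w/p_0,\qquad q=f_u,\qquad Q=qP,\qquad Y=m+G.$$
Then $Pf_w=1$ and $b=\|\sqrt q-1\|_2$. For $g\in H$ and $f\in L^1(P)$ we have
$$Pg=0,\quad K1=0,\quad \langle Kf,g\rangle_H=P(fg),\quad \|g\|_\infty\le\kappa\|g\|_H,\quad \|Kf\|_H\le\kappa P|f|.$$
The strongly convex problem defining $u$ has the first-order condition
$$u+nKq=0. \tag{1}$$
The coefficients of $Y$ in the basis $(e_j)$ are centred and uncorrelated, with variances $(a_j+a_j^2)/n$. Hence
$$E\|Y\|_2^2=4(s_n+v_n),\qquad E\{P(Yf)\}^2\le\frac2n\|f\|_2^2. \tag{2}$$

The Karhunen–Loève series $Z=\sum_j\sqrt{\lambda_j}g_je_j$ converges uniformly, both almost surely and in mean. By the contraction principle,
$$\ell_t\le t^{-1/2}\sum_{j\le N}\|e_j\|_\infty+E\Big\|\sum_{j>N}\sqrt{\lambda_j}g_je_j\Big\|_\infty .$$
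Thus $\ell_t\to0$ as $t\to\infty$, and $\sigma_t\le\sqrt{\pi/2}\,\ell_t\to0$.

The support of $\Pi$ is the uniform closure of $H$, and $w\mapsto\mathrm{KL}(p_0,p_w)$ is continuous. So (A) gives $\inf_{g\in H}\mathrm{KL}(p_0,p_g)=0$. Since $h^2\le\mathrm{KL}$,
$$b_n^2+\frac{\|u_n\|_H^2}{2n}\le\inf_{g\in H}\Big\{\mathrm{KL}(p_0,p_g)+\frac{\|g\|_H^2}{2n}\Big\}\to0. \tag{3}$$
Also $s_n\le v_n\to0$ by dominated convergence, and infinite rank gives $nv_n\to\infty$. This proves the first assertions of Theorem 1.

### Reduction to finite rank

Fix $n$, truncate the series for $Z$ after $N$ terms, and let $N\to\infty$. Then:

* The kernels $K_t^N$ converge uniformly, and $E\|G_t^N-G_t\|_\infty\to0$.
* We have $u^N\to u$ in $H$. Indeed, by strong convexity, $\frac12\|u^N-u\|_H^2$ is at most the excess of the objective at the $N$th projection of $u$.
* For each data set the posteriors converge weakly on $C(\mathcal X)$. The likelihood is continuous and at most $Ce^{2n\|w\|_\infty}$, so it is uniformly integrable by Jensen's inequality and Fernique's theorem.

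All deterministic quantities of Section 2 therefore converge. Any sequence of couplings $(X,W^N,G^N)$ is tight, and its limit points are couplings for the full prior. Upper bounds on the probability that a distance exceeds a threshold pass to the limit by the portmanteau theorem.

It thus suffices to prove our non-asymptotic bounds, namely (5) below and Theorem 3, when $\dim H<\infty$, with constants independent of the dimension. We assume finite rank in those proofs and in Lemmas 6 and 7.

### Three lemmas

**Lemma 6.** *$E\|m\|_\infty\le C(\ell+\ell^2)$ for a universal constant $C$.*

*Proof.* The RKHS norm of $G$ is given by $\|g\|_{(n)}^2=\|g\|_H^2+n\|g\|_2^2$. Let $\mathcal F=\{K_n(x,\cdot):x\in\mathcal X\}\cup\{0\}$. Its members have $P$-mean zero, and $\|m\|_\infty=\sup_{f\in\mathcal F}|\sum_if(X_i)|$.

Recall Talagrand's functionals
$$\gamma_r(\mathcal F,d)=\inf\sup_f\sum_{k\ge0}2^{k/r}\operatorname{diam}_dA_k(f).$$
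The infimum is over increasing partitions $\mathcal A_k$ with $|\mathcal A_0|=1$ and $|\mathcal A_k|\le2^{2^k}$, and $A_k(f)$ is the cell containing $f$. We use three published facts.

1. Bernstein's inequality and generic chaining [18, Theorem 2.2.23] give
$$E\|m\|_\infty\le C\gamma_2(\mathcal F,\sqrt n\|\cdot\|_2)+C\gamma_1(\mathcal F,\|\cdot\|_\infty).$$
2. The majorizing measure theorem [18, Theorem 2.4.1] gives $\gamma_2(\mathcal F,\|\cdot\|_{(n)})\le C\ell$.
3. By the dual Sudakov inequality [13, §3.3], the unit ball of $\|\cdot\|_{(n)}$ can be covered by $2^{2^k}$ sup-norm balls of radius $C\ell2^{-k/2}$.

By fact 2, the $\gamma_2$ term in fact 1 is at most $C\ell$. For the $\gamma_1$ term, take partitions $\mathcal A_k$ that realise fact 2. Using fact 3, split each $A\in\mathcal A_k$ into at most $2^{2^k}$ sets of sup-norm diameter at most $C\ell2^{-k/2}\operatorname{diam}_{(n)}A$. Call the resulting partition $\mathcal B_k$.

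The common refinement of $\mathcal B_0,\dots,\mathcal B_k$ has at most $2^{2^{k+2}}$ cells. Use it at level $k+2$, and use the trivial partition at levels 0 and 1. Since $\operatorname{diam}_\infty\mathcal F\le2\sigma^2$,
$$\gamma_1(\mathcal F,\|\cdot\|_\infty)\le6\sigma^2+C\ell\sup_f\sum_k2^{k/2}\operatorname{diam}_{(n)}A_k(f)\le C\ell^2.\qquad\square$$

The symmetrised Kullback–Leibler divergence is
$$J(w,v)=P[(f_w-f_v)(w-v)]\ \ge\ h^2(p_w,p_v).$$

**Lemma 7.** *Let $\chi\ge0$ be a nonzero bounded Lipschitz function on $H$. Let $\tilde G$ be independent of $X$, with density proportional to $\chi^2$ relative to the law of $G$. Put*
$$y=m+\tilde G,\qquad V=u+y,\qquad r=f_V-q-y.$$
*A posterior draw $W$ can be coupled with $V$ so that $D=W-V$ and $\mathcal E=\|D\|_H^2+nJ(W,V)$ satisfy*
$$E[\mathcal E\mid X]\le E\big[-nP(rD)+2\|\nabla\log\chi(\tilde G)\|_H\|D\|_H\ \big|\ X\big]<\infty .$$

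*Proof.* We use the monotonicity of the Wasserstein gradient of entropy [1, §10.1.1 and Theorem 10.4.6]. Let $\varrho_0,\varrho_1$ be locally Lipschitz probability densities on a Euclidean space, with finite second moments and finite Fisher information. Then their optimal quadratic coupling $(V,W)$ satisfies
$$E\langle\nabla\log\varrho_1(W)-\nabla\log\varrho_0(V),\,W-V\rangle\ge0 .$$
Apply this on $H$, conditionally on $X$. The optimal coupling is unique and depends measurably on $X$.

The posterior density is $\varrho_1\propto e^{-U}$, where
$$U(w)=\tfrac12\|w\|_H^2-\sum_iw(X_i)+n\log\int e^w\,d\nu .$$
Its gradient $\nabla U(w)=w-(I+nK)m+nKf_w$ is Lipschitz, and
$$\langle\nabla U(W)-\nabla U(V),D\rangle_H=\mathcal E.$$
By (1), for every $y\in H$,
$$\nabla U(u+y)=(I+nK)(y-m)+nK(f_{u+y}-q-y). \tag{4}$$
Finally, $\nabla\log\varrho_0(V)=-(I+nK)\tilde G+2\nabla\log\chi(\tilde G)$. Hence
$$\nabla U(V)+\nabla\log\varrho_0(V)=nKr+2\nabla\log\chi(\tilde G),$$
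and the claim follows. $\square$

**Lemma 8.** *Let $L=\log(p_w/p_v)$ and $J=J(w,v)$. Let $\bar q\ge0$ satisfy $P\bar q=1$ and $f_v\ge\bar q/2$. Then, for any $\psi$ with $|\psi|\le1/32$,*
$$P(\bar q|L|)\le2\sqrt J+4J,\qquad |P(\bar q\psi L)|\le J/8+8P(\bar q\psi^2).$$

*Proof.* Put $\omega(t)=\min(t^2,|t|)$. We have $J=P[f_v(e^L-1)L]$ and $(e^t-1)t\ge\omega(t)/2$. Therefore $P[\bar q\,\omega(L)]\le4J$. Now use $|t|\le\sqrt{\omega(t)}+\omega(t)$ and $|\psi t|\le\omega(t)/32+8\psi^2$. $\square$

## 4. Proofs of Theorem 1 and Corollary 2

### Part (b)

Fix $M\ge1$ and put $\epsilon=\ell^{1/4}$. Below, $C$ is universal and $C_M$ depends only on $M$ and an upper bound for $\kappa$. Suppose $\ell+b$ is smaller than a constant depending on the same two quantities. We construct a coupling such that, for all $x>0$,

$$\Pr\big(h(p_W,p_{u+Y})>x\rho\big)\le C\epsilon^3+\frac C{x^2}\Big(\frac{\kappa^2\epsilon}{n\rho^2}+\epsilon^2+\sigma_M^2\Big)+\frac{C_M}{x^2}\Big(\frac1n+b^4\Big). \tag{5}$$

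Letting $n\to\infty$, with $M\to\infty$ sufficiently slowly, then proves (b).

**Step 1: a cut-off.** Apply Lemma 7 with
$$\chi(g)=\min\{1,(2-\|g\|_\infty/\epsilon)_+\}.$$
Markov's inequality gives $\Pr(\|G\|_\infty\ge\epsilon)\le\epsilon^3\le1/2$. So the law of $\tilde G$ has density at most 2 relative to that of $G$. Moreover, the two can be coupled, independently of $X$, with $\Pr(\tilde G\ne G)\le\epsilon^3$.

The function $\chi$ is $(\kappa/\epsilon)$-Lipschitz and is constant on $\{\|g\|_\infty<\epsilon\}$. Therefore
$$E\|\nabla\log\chi(\tilde G)\|_H^2\le2E\|\nabla\chi(G)\|_H^2\le2\kappa^2\epsilon. \tag{6}$$

Let $\Omega=\{\|m\|_\infty\le\epsilon\}$, an event determined by $X$. Lemma 6 gives $\Pr(\Omega^c)\le C\epsilon^3$. On $\Omega$ we have $\|y\|_\infty\le3\epsilon$, and hence $f_V=qe^y/Qe^y\ge q/2$. Steps 2 and 3 take place on $\Omega$.

**Step 2: splitting the residual.** Let $B=\{q<1/2\}$. This set is deterministic, and $P(B)\le12b^2$. Direct substitution gives $r=q\psi-y1_B$, where
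$$\psi=\Big(\frac{e^y}{Qe^y}-1-y\Big)+y\big[(1-q^{-1})1_{B^c}+1_B\big].$$
The first bracket is $O(y^2+Qy^2+|Qy|)$. From $q\le2+2(\sqrt q-1)^2$, $Py=0$ and $P|q-1|\le2b$ we get
$$Qy^2\le2\|y\|_2^2+2\|y\|_\infty^2b^2,\qquad |Qy|\le2\|y\|_\infty b. \tag{7}$$
On $B^c$ we have $|1-q^{-1}|\le1$ and $(q-1)^2/q\le6(\sqrt q-1)^2$. Also $Q(B)\le6b^2$. Consequently
$$|\psi|\le C\epsilon\le1/32,\qquad Q\psi^2\le C\epsilon^2(\|y\|_2^2+b^2).$$

Let $L=\log(p_W/p_V)$. Since $PD=0$, we have $L=D+PL$. Since $Pr=0$,
$$P(rD)=P(rL)=Q(\psi L)-P(y1_BL).$$
Lemma 8 bounds the first term:
$$n|Q(\psi L)|\le\mathcal E/8+Cn\epsilon^2(\|y\|_2^2+b^2). \tag{8}$$

**Step 3: the set $B$.** On $B$ the likelihood may have almost no curvature, so we use the curvature of the prior. Put
$$\zeta=nK(y1_B),\qquad \xi_1=\|(I+MK)^{-1}\zeta\|_H,\qquad \xi_2=2M\kappa\xi_1+n|P(y1_B)|.$$
Then
$$n|P(y1_BD)|=\big|\langle(I+MK)^{-1}\zeta,\ D+MKD\rangle_H\big|\le\xi_1\big(\|D\|_H+M\kappa P|D|\big).$$
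Using $L=D+PL$ and $P|D|\le2P|L|$, we obtain
$$n|P(y1_BL)|\le\xi_1\|D\|_H+\xi_2P|L|.$$
Next, $\|L\|_\infty\le2\|D\|_\infty\le2\kappa\sqrt{\mathcal E}$. By Lemma 8,
$$P|L|\le2Q|L|+P(B)\|L\|_\infty\le\big(4n^{-1/2}+2\kappa P(B)\big)\sqrt{\mathcal E}+8\mathcal E/n.$$
Since $\|y\|_\infty\le1$, we have $\xi_2\le(2M\kappa^2+1)nP(B)$. This is at most $n/64$ when $b$ is small. Thus
$$n|P(y1_BL)|\le\mathcal E/8+\big\{\xi_1+(4n^{-1/2}+24\kappa b^2)\xi_2\big\}\sqrt{\mathcal E}. \tag{9}$$

**Step 4: expectations.** The law of $y$ has density at most 2 relative to that of $Y$. By (2), $E\|y\|_2^2\le8\rho^2$, and
$$E\xi_1^2=\sum_j\frac{n^2\lambda_j\,E\{P(y1_Be_j)\}^2}{(1+M\lambda_j)^2}\le4n\int_BK_M(x,x)\,dP(x)\le48\,\sigma_M^2\,nb^2 .$$
Likewise $E\xi_2^2\le C_Mnb^2$.

Insert (8) and (9) in Lemma 7 and integrate over $\Omega$. Use (6), and absorb the factors $\sqrt{\mathcal E}$ by Young's inequality. This gives
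$$E[\mathcal E1_\Omega]\le C\big(\kappa^2\epsilon+\epsilon^2n\rho^2+\sigma_M^2nb^2\big)+C_M(n^{-1}+b^4)\,nb^2.$$
Now $nh^2(p_W,p_V)\le\mathcal E$ and $b\le\rho$. Markov's inequality and Step 1 give (5). $\square$

### Part (a)

Let $Py=0$ and $\|y\|_\infty\le1$. Expanding $\sqrt{f_{u+y}}=\sqrt q\,e^{y/2}(Qe^y)^{-1/2}$ and using (7) yields
$$\big\|\sqrt{f_{u+y}}-\sqrt q-y/2\big\|_2\le C\|y\|_\infty(\|y\|_2+b). \tag{10}$$
By Lemma 6, $\|Y\|_\infty=o_P(1)$. By (2), $\|Y\|_2=O_P(\rho)$. With $\mu=\sqrt q+m/2$, part (b) therefore gives
$$\big\|\sqrt{f_W}-\mu-G/2\big\|_2=o_P(\rho). \tag{11}$$

The variable $n\|G\|_2^2$ has mean $\sum a_j$ and variance $2\sum a_j^2$. Also $n\|m\|_2^2=\|\sum_i\phi(X_i)\|_{\ell^2}^2$, where the vector $\phi(x)=(a_je_j(x)/\sqrt n)_j$ is centred and satisfies $\|\phi(x)\|^2\le\sigma^2$. Separating diagonal and off-diagonal terms shows that this variable has mean $\sum a_j^2$ and variance at most $\sigma^2\sum a_j^2+2\sum a_j^4$.

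Thus $\|G\|_2^2$ and $\|m\|_2^2$ both have standard deviation $O(\rho/\sqrt n)=o(\rho^2)$. The centred variable $P[(\sqrt q-1)m]$ has variance at most $b^2/n$. Hence
$$\|\mu-1\|_2^2=b^2+s_n+o_P(\rho^2). \tag{12}$$

Let $F\in L^2(P)$ be any function of the data. Given $X$, the variable $P[(\mu-F)G]$ is centred, with variance at most $\|\mu-F\|_2^2/n$. So (11) gives
$$\|\sqrt{f_W}-F\|_2^2=\|\mu-F\|_2^2+v_n+o_P\big(\rho^2+\|\mu-F\|_2^2\big). \tag{13}$$
Take $F=1$ and use (12). The result is $h^2(p_W,p_0)=\rho^2+o_P(\rho^2)$. $\square$

### Part (c)

Put $v=w_0-\eta=nK\eta\in H$ and $\psi=f_v-1+\eta$. Since $f_v=e^{-\eta}/Pe^{-\eta}$ and $P\eta=0$, we have
$$P\psi=0,\qquad\|\psi\|_\infty\to0,\qquad\|\psi\|_2=o(\|\eta\|_2),\qquad h(p_v,p_0)=(\tfrac12+o(1))\|\eta\|_2.$$
Moreover $v+nKf_v=nK\psi$. Subtract this from (1) and pair with $u-v$ to get
$$J(u,v)\le|P[\psi\log(p_u/p_v)]|.$$
Lemma 8 with $\bar q=1$ gives $J(u,v)\le10\|\psi\|_2^2$. Hence $b=(\frac12+o(1))\|\eta\|_2$.

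Finally, $\eta_n\to0$ forces $w_0$ to lie in the closed span of the $e_j$. So $\|\eta\|_2^2=\sum_j\{P(w_0e_j)\}^2(1+n\lambda_j)^{-2}$. $\square$

### Corollary 2

By Markov's inequality, (13) holds with posterior probability tending to 1, in probability. For $F=\sqrt{f_{u+m}}$, (10) gives $\|\mu-F\|_2=o_P(\rho)$. Comparing with balls centred at $p_{u+m}$ therefore gives $\hat r^2\le v_n+o_P(\rho^2)$.

For $F=\sqrt{\hat p/p_0}$, the mass constraint and (13) give
$$\hat r^2\ge(1-o_P(1))\|\mu-F\|_2^2+v_n-o_P(\rho^2).$$
Hence $\hat r^2=v_n+o_P(\rho^2)$ and $\|\mu-F\|_2=o_P(\rho)$. Now apply (12). $\square$

## 5. Proof of Theorem 3

Put $A=(I+nK)^{-1}$ and $S=nKA$. The operator $S$ has kernel $nK_n$, so $\|Sf\|_\infty\le\Lambda\|f\|_\infty$.

For continuous $z$ with $Pz=0$, let $R(z)=e^z/Pe^z-1-z$. On this subspace, $R$ and its derivative vanish at zero. Thus, whenever $\|z\|_\infty,\|z'\|_\infty\le t\le1$,
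$$\|R(z)-R(z')\|_\infty\le Ct\|z-z'\|_\infty. \tag{14}$$

**The bias.** If $c$ is small, (14) shows that $z\mapsto-\eta-SR(z)$ is a contraction of the set $\{z:Pz=0,\ \|z\|_\infty\le2\|\eta\|_\infty\}$. Its fixed point satisfies $w_0+z=-nKf_{w_0+z}$, which is (1). Hence $z=u-w_0$, and $\|z+\eta\|_\infty\le C\Lambda\|\eta\|_\infty^2$.

**Three diffusions.** Lemma 7 with $\chi=1$ gives a coupling $(X,W(0),G(0))$. Put $V(0)=u+m+G(0)$. Since $P|r|\le2+\|Y\|_2$,
$$E\|W(0)-V(0)\|_H^2\le n^2\kappa^2E(2+\|Y\|_2)^2\le Cn^2.$$

Let $\mathsf B$ be an independent standard Brownian motion on $H$. Starting from these values, let both $W(t)$ and $V(t)$ solve
$$dw=-A\nabla U(w)\,dt+\sqrt{2A}\,d\mathsf B,$$
and let
$$dG(t)=-G(t)\,dt+\sqrt{2A}\,d\mathsf B.$$
Given $X$, the process $W(t)$ is stationary with the posterior law, and $G(t)$ is stationary with the law of $G$. So $(X,W(T),G(T))$ is a coupling for every $T$. We take $T=n(1+n\kappa^2)$.

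**Mixing.** We have $\|g\|_{(n)}^2=\langle g,A^{-1}g\rangle_H\le(1+n\kappa^2)\|g\|_H^2$. Therefore
$$\frac d{dt}\|W-V\|_{(n)}^2=-2\langle\nabla U(W)-\nabla U(V),W-V\rangle_H\le-\frac{2\|W-V\|_{(n)}^2}{1+n\kappa^2}.$$
It follows that $E\|W(T)-V(T)\|_\infty^2\le Cn^3e^{-2n}$. So, with probability at least $1-C/n$,
$$\|W(T)-V(T)\|_\infty\le n^{-2}\le\Lambda\delta\tau. \tag{15}$$

**The noise.** Bousquet's inequality [2] applies to centred functions bounded by $\sigma^2$ with $nPf^2\le\sigma^2$, as the functions $K_n(x,\cdot)$ are. It gives
$$\|m\|_\infty\le2E\|m\|_\infty+C\big(\sigma\sqrt{\log n}+\sigma^2\log n\big)$$
with probability at least $1-1/n$. By Lemma 6, the right side is at most $C\tau$.

The process $G(t)$ has the law of $e^{-t}\sqrt A\,\mathsf B(e^{2t})$. Lévy's maximal inequality gives $E\sup_{t\le1}\|G(t)\|_\infty\le2e\ell$. Apply Borell's inequality on each of $\lceil T\rceil$ unit intervals and take a union bound. With probability at least $1-C/n$,
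$$\sup_{t\le T}\|m+G(t)\|_\infty\le C\tau. \tag{16}$$

**The remainder.** Put $D(t)=V(t)-u-m-G(t)$. By (4),
$$D'(t)=-D(t)-S\big[R(z+m+G(t)+D(t))-R(z)\big],\qquad D(0)=0.$$
Work on the event (16). As long as $\|D(t)\|_\infty\le\tau$, (14) bounds the last term by $C\Lambda\delta\tau$ in supremum norm. Variation of constants then gives $\|D(t)\|_\infty\le C\Lambda\delta\tau$, which is less than $\tau/2$ if $c$ is small. By continuity this bound holds on all of $[0,T]$. Combining it with (15) proves the theorem. $\square$

## 6. Proofs for the standard priors

### Corollary 4

Put $s=\gamma/2$, and let $I^sf(x)=\Gamma(s)^{-1}\int_0^x(x-t)^{s-1}f(t)\,dt$.

**Eigenvalues.** On an interval of length $l$, the singular values of $I^s$ are asymptotic to $(l/(\pi j))^s$ [19].

First let the weight $p_0$ be a step function, and split $\sqrt{p_0}\,I^s$ into blocks along its steps. The off-diagonal blocks have singular values $o(j^{-s})$. Indeed, their kernels are smooth except at one corner in the case of adjacent intervals. An $\varepsilon\times\varepsilon$ corner is a compression of $I^s$ on an interval of length $2\varepsilon$, and $\varepsilon$ is arbitrary.

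By Ky Fan's inequality, the counting functions of the diagonal blocks therefore add asymptotically. A continuous weight is squeezed between step functions, using the min–max principle. The polynomial part and the centring are finite-rank perturbations. Hence
$$\lambda_j\sim\Gamma(s)^2\Big(\frac1{\pi j}\int_0^1p_0^{1/\gamma}\Big)^{\gamma}.$$
We have $\int_0^\infty(1+x^\gamma)^{-1}dx=\pi/(\gamma\sin(\pi/\gamma))$, and squaring the integrand multiplies the integral by $1-1/\gamma$. Thus
$$v_n\sim\frac{\Gamma(s)^{2/\gamma}\int_0^1 p_0^{1/\gamma}}{4\gamma\sin(\pi/\gamma)}\,n^{-2\alpha/\gamma},\qquad s_n\sim(1-1/\gamma)\,v_n. \tag{17}$$

**Upper bounds on the bias.** The RKHS $\mathbb H$ of the uncentred process is the sum of $I^sL^2$ and the polynomials of degree at most $\lceil\alpha\rceil$. By Taylor's formula it contains $C^\infty[0,1]$. Define the seminorms
$$k_n(w)=\inf_{g\in\mathbb H}\big(\|w-g\|_\infty+n^{-1/2}\|g\|_{\mathbb H}\big).$$
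Hoeffding's lemma gives $\mathrm{KL}(p_0,p_g)\le\|g-w_0\|_\infty^2/2$. So (3) yields
$$b_n+n^{-1/2}\|u_n\|_H\le2k_n(w_0). \tag{18}$$

By [20, Theorem 4.3], each $w\in C^\alpha$ satisfies
$$\inf\{\|g\|_{\mathbb H}^2:\|g-w\|_\infty<\varepsilon\}=O(\varepsilon^{-1/\alpha}).$$
Thus $k_n(w)=O(n^{-\alpha/\gamma})$. The uniform boundedness principle improves this to $k_n(w)\le Cn^{-\alpha/\gamma}\|w\|_{C^\alpha}$.

If $\beta>\alpha$, then $w_0$ is a $C^\alpha$-limit of smooth functions, each of which has $k_n=O(n^{-1/2})$. Hence $k_n(w_0)=o(n^{-\alpha/\gamma})$.

If $\beta\le\alpha$, mollify $w_0$ at scale $\theta=n^{-1/\gamma}$. This gives
$$k_n(w_0)\lesssim\theta^\beta+n^{-\alpha/\gamma}\theta^{\beta-\alpha}\lesssim n^{-\beta/\gamma}.$$
Parts (a) and (b) now follow from (17), (18), Theorem 1 and Corollary 2.

**A matching lower bound.** Take $p_0=p_w$ with
$$w(x)=\sum_{i\ge0}N^{-i\beta}\cos(2\pi N^ix),$$
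where $N$ is a large even integer. For non-integer $\beta$, this function lies in $C^\beta$.

Let $k=\lceil\alpha\rceil+1>s$, and let $\Delta_\theta^k$ be the $k$th difference with step $\theta=N^{-j}/2$. It annihilates the terms with $i>j$ and multiplies term $j$ by $(-2)^k$. The terms with $i<j$ contribute at most $\pi^kN^{-j\beta}\sum_{l\ge1}N^{-l(k-\beta)}$. For large $N$, therefore, $|\Delta_\theta^kw|\ge c\theta^\beta$ on a subset of $[0,1/2]$ of measure $1/3$.

On the other hand, $\|\Delta_\theta^k\,x_+^{s-1}\|_{L^1(\mathbb R)}=C\theta^s$. Young's convolution inequality and (18) give
$$\|\Delta_\theta^ku_n\|_{L^2[0,1/2]}\lesssim\theta^s\|u_n\|_H\lesssim\theta^\beta(\theta n^{1/\gamma})^{s-\beta}.$$
Choose $j$ so that $\theta n^{1/\gamma}\in[c_1/N,c_1]$, with $c_1$ small. By Chebyshev's inequality, $|\Delta_\theta^k\log q|\ge c\theta^\beta/2$ on a set of measure $1/4$.

It follows that $|\log q|\gtrsim\theta^\beta$ on a set of measure at least $1/(4k+4)$. Hence $b_n\gtrsim n^{-\beta/\gamma}$. Then $v_n=o(b_n^2)$, and (c) follows from Corollary 2. $\square$

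### Corollary 5

We may assume $\beta\le\alpha$. Let $t$ be large and put $\theta=t^{-1/\gamma}$.

After centring, $\|g\|_H^2$ is the quadratic form $\int g\,\mathcal Lg\,d\nu$. For the Matérn prior, $\mathcal L$ is the Fourier multiplier $(1+|\omega|^2)^{\gamma/2}1_{\omega\ne0}$. For Brownian motion, it is $-d^2/dx^2$ with Neumann boundary conditions. Define
$$\tilde Sf=(\mathcal L+tp_0)^{-1}(tp_0f).$$
Then $\tilde S1=1$ and $P\tilde Sf=Pf$. Testing against elements of $H$ shows that $tK(I+tK)^{-1}f=\tilde Sf-Pf$.

**The quantity $\Lambda_t$ is bounded.** For Brownian motion, the maximum principle gives $\|\tilde Sf\|_\infty\le\|f\|_\infty$.

On the torus, let $a\in[\min p_0,\max p_0]$. The operator $t(\mathcal L+ta)^{-1}$ is convolution with a kernel $k_a$. Apart from an $O(1/t)$ correction at $\omega=0$, its multiplier is $\Phi_a(\theta\omega)$, where
$$\Phi_a(\zeta)=\big(a+(\theta^2+|\zeta|^2)^{\gamma/2}\big)^{-1}.$$
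Since $\gamma>d$, all derivatives of $\Phi_a$ of order at most $d$ are bounded by $C(1+|\zeta|)^{-\gamma}$, uniformly in $a$ and $\theta\le1$. Plancherel's theorem and the Cauchy–Schwarz inequality give
$$\int_{\mathbb R^d}(1+|x|)^{1/4}|\check\Phi_a(x)|\,dx\le C.$$
By Poisson summation, $\|k_a\|_{L^1}\le C$. Moreover, the mass of $|k_a|$ outside any fixed neighbourhood of zero tends to 0 as $t\to\infty$, uniformly in $a$.

For bounded $f$, the function $g=\tilde Sf$ is continuous and satisfies
$$g=k_a*[p_0f+(a-p_0)g].$$
Evaluate this at a maximiser $x_0$ of $|g|$, with $a=p_0(x_0)$. Uniform continuity of $p_0$ gives $\|g\|_\infty\le C\|f\|_\infty+o(1)\|g\|_\infty$. Thus $\Lambda_t=O(1)$.

**The bias.** Let $g$ be a smooth Fourier truncation of $w_0$ at frequency $1/\theta$. For Brownian motion, apply the truncation to the even periodic extension. The standard Jackson and Bernstein estimates give
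$$\|g-w_0\|_\infty\lesssim\theta^\beta,\qquad\|\mathcal Lg\|_\infty\lesssim\theta^{\beta-\gamma}.$$
Since $g-\tilde Sg=\tilde S(\mathcal Lg/(tp_0))$, we obtain $\|\eta_t\|_\infty=\|w_0-\tilde Sw_0\|_\infty\lesssim\theta^\beta$.

**The fluctuation.** The standard deviation of $G_t(x)-G_t(x')$ equals
$$\sup\Big\{g(x)-g(x'):\ \int g\,\mathcal Lg\,d\nu+t\operatorname{Var}_Pg\le1\Big\}.$$
The variances under $P$ and under the uniform law are comparable. Expanding in the Fourier basis, or the cosine basis for Brownian motion, gives
$$E\big(G_t(x)-G_t(x')\big)^2\lesssim\sum_{\omega\ne0}\frac{\min(1,|\omega||x-x'|)^2}{|\omega|^\gamma+t}\lesssim\theta^{2\alpha}\min\Big(1,\frac{|x-x'|}\theta\Big)^{\alpha\wedge1}.$$
Testing the supremum with a smooth bump of width $\theta$ shows that this variance is at least $c\theta^{2\alpha}$ when $|x-x'|\ge\theta$. Since $PG_t=0$, the inequalities of Dudley and Sudakov give
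$$\sigma_t\lesssim\theta^\alpha,\qquad\ell_t\asymp\theta^\alpha\sqrt{\log t}.$$

**Part (a).** Take $t=n$. Then $\tau_n\asymp\ell_n$, $\sigma_n=o(\ell_n)$ and $\Lambda_n\delta_n\to0$. By Theorem 3, with probability tending to 1,
$$\|W-w_0-(Y-\eta_n)\|_\infty\le C\delta_n^2,\qquad \|Y\|_\infty\le C\tau_n.$$
Anderson's inequality, applied given $X$, and Borell's inequality give
$$\Pr(\|Y-\eta_n\|_\infty\le\ell_n/2)\le\Pr(\|G_n\|_\infty\le\ell_n/2)\to0.$$
Also $\|Y-\eta_n\|_\infty\ge\|\eta_n\|_\infty-C\tau_n$. Together these bounds show that $\|W-w_0\|_\infty\asymp\delta_n$ with probability tending to 1.

Finally, $\log(p_W/p_0)=W-w_0+O(\|W-w_0\|_\infty^2)$. So $\|p_W-p_0\|_\infty$ has the same order.

**Part (b).** Take $t=n/\log n$. For the prior $Z/\sqrt{\log n}$ at sample size $n$, the quantities $\Lambda,\eta,\ell,\sigma$ equal
$$\Lambda_t,\qquad\eta_t,\qquad\ell_t/\sqrt{\log n},\qquad\sigma_t/\sqrt{\log n},$$
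computed for $Z$. Hence $\Lambda=O(1)$ and $\delta_n\lesssim t^{-\alpha/\gamma}$. Theorem 3 gives the claim. $\square$
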